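\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[utf8]{inputenc} \usepackage[T1]{fontenc} \usepackage{lmodern}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eins}{\mathbf{1}}
\newcommand{\set}[1]{\left\{#1\right\}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
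\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{Pure infiniteness and absorption up to homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a unital, separable, simple, nuclear \cstar-algebra that is not purely infinite, although all of its non-zero projections are properly infinite. This answers a question left open by Rørdam's example of a simple \cstar-algebra with a finite and an infinite projection. More generally, every Kirchberg algebra satisfying the UCT is shown to be shape equivalent to a simple, nuclear \cstar-algebra $A$ that is not purely infinite. The embedding $A\to A\otimes\CO_\infty$ becomes invertible under every continuous homotopy functor, so no such functor detects pure infiniteness. The examples come from crossed products. Every UCT Kirchberg algebra turns out to carry a pointwise outer flow whose crossed product is simple and traceless, but not purely infinite.
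\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

\noindent
This paper takes a cue on homotopic embeddings from Szabó's work \cite{Szabo} on strongly self-absorbing \cstar-dynamical systems and treats a question about infinite simple \cstar-algebras. The question belongs to the infinite half of the Elliott program, where the Kirchberg--Phillips theorem \cite{Kirchberg, KP, Phillips} classifies the separable, simple, nuclear and purely infinite \cstar-algebras in the UCT class by $K$-theory. Pure infiniteness, as introduced by Cuntz \cite{Cuntz}, makes two demands on a simple \cstar-algebra. All non-zero projections have to be infinite, and every non-zero hereditary subalgebra has to contain such a projection. We are concerned with whether the second demand is redundant for unital \cstar-algebras.

For a long time it was not known whether a single infinite projection forces a simple \cstar-algebra to be purely infinite. Rørdam \cite{Rordam03} showed that it does not, using the Euler class obstructions that Villadsen \cite{Villadsen} had brought into the subject. In his example, the failure is witnessed by a finite projection. This left the following question: \emph{is a unital, simple \cstar-algebra purely infinite if all of its non-zero projections are infinite?} We refer to \cite{Rordam06, STW} for this circle of problems. I know of no earlier answer, with or without nuclearity. The closest result in spirit is due to Toms \cite{Toms08}, who found non-isomorphic simple, nuclear, stably finite \cstar-algebras that agree under all continuous homotopy functors. Rørdam's example, like the recent failure of $K_1$-injectivity for simple \cstar-algebras \cite{Toms26}, is detected by such a functor. In the positive direction, strict comparison of positive elements has been shown in the preprint \cite{OpenAI} to imply $\CZ$-stability for separable, simple, nuclear, non-elementary \cstar-algebras.

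Our main objective is to give a negative answer, in a form that covers all continuous homotopy invariants at once. Let us call a separable \cstar-algebra $A$ homotopically $\CO_\infty$-stable if the first-factor embedding $A\to A\otimes\CO_\infty$ induces a bijection under every homotopy invariant functor that commutes with inductive limits. All non-zero projections over such an algebra are properly infinite. For every UCT Kirchberg algebra $C$, we construct a separable, simple, nuclear and homotopically $\CO_\infty$-stable \cstar-algebra $A$ with $A\otimes\CO_\infty\cong C$, which has a non-zero hereditary subalgebra without non-zero projections; see Theorem \ref{main}. The algebra $A$ is shape equivalent to $C$, and it is unital if $C$ is. In particular, one may take $C=\CO_2$ or $C=\CO_\infty$.

A theme that we share with \cite{Szabo}, and which goes back to Dadarlat--Winter \cite{DW} in the absence of a group action, is the homotopy-theoretic content of tensorial absorption. In \cite{Szabo}, what drives the permanence properties of absorption is that the factor embeddings of a self-absorbing system can be connected by paths. A product type circle action on the CAR algebra shows there that these paths may exist without equivariant $\CZ$-stability. We also use paths, but without an implementation by unitaries. That is, we build an inductive system whose connecting maps are homotopic to those of an $\CO_\infty$-absorbing system, and the homotopy is supplied by a product type flow. After taking crossed products by $\IR$, the frequencies of this flow become parameters of the dual flow, and can be moved continuously to zero. Projections do not notice this deformation. A positive element with small spectral support, on the other hand, is spread over pairwise orthogonal translates if the frequencies grow geometrically. An Euler class obstruction therefore survives in the limit. The obstruction itself is Rørdam's, adapted in the third section to carry a flow and an involution.

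The construction also has a dynamical consequence. Kishimoto \cite{Kishimoto} proved that Rokhlin flows on unital Kirchberg algebras have simple and purely infinite crossed products. For quasi-free flows on the Cuntz algebras $\CO_n$, the work of Kishimoto--Kumjian \cite{KK} shows that a simple crossed product without traces is purely infinite. We find that the latter statement fails for a suitable pointwise outer flow on every UCT Kirchberg algebra; see Theorem \ref{flows}.

Since our examples have few projections, they say nothing about the companion problem of whether an infinite simple \cstar-algebra of real rank zero is purely infinite.


\section{Preliminaries}

\begin{nota}
The following conventions are in force throughout.
\begin{itemize}[leftmargin=*]
\item $\CK$ denotes the compact operators on $\ell^2$, and $\CM(A)$ is the multiplier algebra of $A$. Simple \cstar-algebras are non-zero.
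\item For positive elements $a,b$ in $M_\infty(A)=\bigcup_n M_n(A)$, we write $a\precsim b$ if $x_n^*bx_n\to a$ for suitable matrices $x_n$. Recall that the set of all $a$ with $a\precsim b$ is closed, and that $\|a-b\|<\eps$ implies $(a-\eps)_+\precsim b$. The direct sum of $n$ copies of $b$ is $b^{\oplus n}$.
\item Spaces are non-empty, second-countable, locally compact and Hausdorff. Line bundles are complex and carry a hermitian metric. The Hilbert module of continuous sections of $L$ vanishing at infinity is $\Gamma_0(L)$.
\item A flow is a point-norm continuous action $\alpha:\IR\curvearrowright A$. The canonical unitaries in $\CM(A\rtimes_\alpha\IR)$ are denoted $\lambda_t$. We write $\lambda:\CC_0(\IR)\to\CM(A\rtimes_\alpha\IR)$ for the non-degenerate $*$-homomorphism whose extension sends the function $s\mapsto e^{its}$ to $\lambda_t$. The dual flow $\theta$ is normalized by $\theta_s(\lambda_t)=e^{ist}\lambda_t$, so that $\theta_s(a\lambda(g))=a\lambda(g(\,\cdot+s))$.
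\end{itemize}
\end{nota}

\begin{rem}[see {\cite[Section 4.1]{Rordam02}}] \label{pi}
A simple \cstar-algebra $A$ is purely infinite if each of its non-zero hereditary subalgebras contains an infinite projection. Equivalently, $A\not\cong\IC$ and $a\precsim b$ for all non-zero positive $a,b\in A$. This property is invariant under stable isomorphism. A Kirchberg algebra is a separable, simple, nuclear and purely infinite \cstar-algebra. It is always either unital or stable.
\end{rem}

\begin{theorem}[see \cite{Kirchberg, KP, Phillips, Rordam02}] \label{KP}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $A$ is separable, simple and nuclear, then $A\otimes\CO_\infty$ is a Kirchberg algebra. Every Kirchberg algebra $A$ satisfies $A\cong A\otimes\CO_\infty$.
\item Stable UCT Kirchberg algebras with isomorphic $K$-groups are isomorphic. The same holds for unital ones, provided that the isomorphism on $K_0$ preserves the class of the unit.
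\end{enumerate}
\end{theorem}

Let $E$ be a \cstar-correspondence over a \cstar-algebra $P$. Its Toeplitz--Pimsner algebra $\CT_E$ is the universal \cstar-algebra generated by a copy of $P$ and a linear copy of $E$, subject to $\xi^*\eta=\langle\xi,\eta\rangle$ and $k\xi=k\cdot\xi$ for $\xi,\eta\in E$ and $k\in P$. It is the closed linear span of $P$ and the monomials $\xi_1\cdots\xi_m\eta_n^*\cdots\eta_1^*$. It acts on the Fock module $P\oplus E\oplus E^{\otimes 2}\oplus\cdots$, with $E$ acting by creation operators. We need the following facts.

\begin{theorem}[see {\cite[4.4]{Pimsner}, \cite[7.2]{Katsura} and \cite[3.1]{FR}}] \label{TP}
Let $P$ be a separable, commutative \cstar-algebra. Let $E=\bigoplus_{j\in J}E_j$ be a direct sum of correspondences over $P$. Suppose that $E$ is separable and full, and that its left action is injective.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
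\item $\CT_E$ is nuclear and the inclusion $P\subset\CT_E$ is a $KK$-equivalence. In particular, $\CT_E$ satisfies the UCT. \label{TP:1}
\item A representation $\sigma$ of $\CT_E$ on a Hilbert space $\CH$ is faithful if, for every finite set $J_0\subset J$, the algebra $P$ acts faithfully on the orthogonal complement of $\sum_{j\in J_0}\sigma(E_j)\CH$. \label{TP:2}
\end{enumerate}
\end{theorem}

\begin{defi} \label{ample}
Let $X$ be a space. Consider a countable family $(\varphi_j,L_j)_{j\in J}$ of continuous maps $\varphi_j:X\to X$ and line bundles $L_j$ over $X$. The associated correspondence over $\CC_0(X)$ is $E=\bigoplus_{j\in J}E_j$, where $E_j=\Gamma_0(L_j)$ has the left action $k\cdot\xi=(k\circ\varphi_j)\xi$. We call the family ample if
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item for every $x\in X$ and every non-empty open set $U\subset X$, one has $\varphi_j(x)\in U$ for infinitely many $j$; \label{ample:a}
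\item there is a relatively compact open set $U_0\subset X$ such that for every $x\in X$, there are infinitely many $j$ for which $L_j$ is trivial and $\varphi_j(x)\in U_0$. \label{ample:b}
\end{enumerate}
\end{defi}

\begin{defi} \label{evinf}
A \cstar-algebra $A$ is called eventually infinite if for every non-zero positive $b\in M_\infty(A)$, there is $N\geq 1$ such that $c\precsim b^{\oplus N}$ for all positive $c\in M_\infty(A)$.
\end{defi}

The next statement is a variant of a well-known way to produce simple Pimsner algebras; compare \cite{Kumjian}.

\begin{prop} \label{simple}
Let $E$ be the correspondence associated with an ample family. Then $\CT_E$ is separable, simple, nuclear and eventually infinite, and $\CC_0(X)\subset\CT_E$ is a $KK$-equivalence.
\end{prop}
\begin{proof}
The module $E$ is separable and full, and its left action is injective by \ref{ample}\ref{ample:a}. So \ref{TP} applies. Since each $\varphi_j$ maps compact sets to compact sets, an approximate unit for $\CC_0(X)$ is also one for $\CT_E$.

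To prove simplicity, let $\sigma$ be a non-zero representation of $\CT_E$. It does not vanish on $\CC_0(X)$, so there is $x\in X$ with $\|\sigma(k)\|\geq|k(x)|$ for all $k\in\CC_0(X)$. Let $J_0\subset J$ be finite and $0\neq k\in\CC_0(X)$. Choose $j\notin J_0$ with $k(\varphi_j(x))\neq 0$, and $\xi\in E_j$ with $\xi(x)\neq 0$. Then
\[
\sigma(\xi)^*\sigma(k)\sigma(\xi)=\sigma\big((k\circ\varphi_j)\langle\xi,\xi\rangle\big)\neq 0.
\]
The range of $\sigma(\xi)$ is orthogonal to the ranges of all operators in $\sigma(E_i)$ for $i\in J_0$. Hence $\sigma$ is faithful by \ref{TP}\ref{TP:2}.

Now fix a positive contraction $e\in\CC_c(X)$ that equals $1$ on $U_0$. Let $d\in\CC_c(X)$ be positive and $J_0\subset J$ finite. By \ref{ample}\ref{ample:b}, the support of $d$ is covered by finitely many sets $\varphi_j^{-1}(U_0)$ with $j\notin J_0$ and $L_j$ trivial. Write $d=\sum_j d_j$ for positive functions $d_j$ supported in these sets, and regard $d_j^{1/2}$ as an element of $E_j$. The sum $\xi$ of these elements satisfies $\xi^*\xi=d$ and $e\xi=\xi$. Repeating this with larger and larger $J_0$, we obtain pairwise orthogonal vectors $\xi_1,\dots,\xi_m\in E$ with the same properties. The row $v=(\xi_1,\dots,\xi_m)$ satisfies $v^*ev=d^{\oplus m}$. Every positive $c\in M_m(\CT_E)$ is a limit of elements of the form $c^{1/2}d^{\oplus m}c^{1/2}$, and so $c\precsim e$.

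Finally, let $b\in M_\infty(\CT_E)$ be positive and non-zero. Choose a positive $e'\in\CC_c(X)$ that equals $1$ on the support of $e$. By simplicity, there are columns $x_1,\dots,x_N$ with $\|e'-\sum_i x_i^*bx_i\|<1/2$. It follows that $e\precsim(e'-1/2)_+\precsim b^{\oplus N}$. Together with the previous paragraph, this shows that $\CT_E$ is eventually infinite.
\end{proof}


\section{Absorption up to homotopy}

\noindent
This section records what remains of tensorial absorption when the connecting maps of an inductive system are changed within their homotopy classes. All \cstar-algebras in it are separable, and $\CD$ is a strongly self-absorbing \cstar-algebra in the sense of \cite{TW}.

\begin{defi}
A continuous homotopy functor is a functor $F$ from separable \cstar-algebras to sets that agrees on homotopic $*$-homomorphisms and commutes with inductive limits of sequences. We call $A$ homotopically $\CD$-stable if
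\[
F(\id_A\otimes\eins):F(A)\to F(A\otimes\CD)
\]
is bijective for every continuous homotopy functor $F$.
\end{defi}

\begin{example} \label{functors}
The monoid $V(A)$ of Murray--von Neumann classes of projections in $A\otimes\CK$ is a continuous homotopy functor. So are the $K$-groups, the monoid $V(\CC(X)\otimes A)$ for a compact space $X$, and the homotopy groups of the group of unitaries in $\eins+A$.
\end{example}

\begin{defi}
We call $A$ and $A'$ linked if one can write
\[
A\cong\varinjlim\,(A_n,\phi_n),\qquad A'\cong\varinjlim\,(A_n,\phi_n')
\]
with the same \cstar-algebras $A_n$, and with $\phi_n$ homotopic to $\phi_n'$ for every $n$.
\end{defi}

Linked \cstar-algebras are shape equivalent \cite[Section 4]{Blackadar85}, and every continuous homotopy functor takes the same value on them. If $A$ and $A'$ are linked, then so are $A\otimes\CK$ and $A'\otimes\CK$.

The homotopical form of self-absorption is the following uniqueness theorem. It is the case of the trivial group in \cite[2.15]{Szabo}. The $K_1$-injectivity assumed in \cite{DW} is automatic by \cite{Winter}.

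\begin{theorem}[see {\cite[2.2]{DW}}] \label{uniqueness}
For any two unital $*$-homomorphisms $\psi_1,\psi_2:\CD\to\CD\otimes\CD$, there is a continuous path of unitaries $(u_t)_{t\geq 0}$ in $\CD\otimes\CD$ with $u_0=\eins$ and $\ad(u_t)\circ\psi_1\to\psi_2$ in point-norm. In particular, $\id_\CD\otimes\eins$ is homotopic to an isomorphism.
\end{theorem}

\begin{prop} \label{linked}
If $A$ is linked to a \cstar-algebra $A'$ with $A'\cong A'\otimes\CD$, then $A$ is homotopically $\CD$-stable.
\end{prop}
\begin{proof}
Let $F$ be a continuous homotopy functor. After identifying $A'$ with $A'\otimes\CD$, the first-factor embedding of $A'$ becomes $\id_{A'}\otimes\id_\CD\otimes\eins$. By \ref{uniqueness}, this map is homotopic to an isomorphism. Thus $F(\id_{A'}\otimes\eins)$ is bijective.

By continuity, $F(\id_A\otimes\eins)$ is the limit of the maps $F(\id_{A_n}\otimes\eins)$, formed along the connecting maps $F(\phi_n)$ and $F(\phi_n\otimes\id_\CD)$. These connecting maps are equal to $F(\phi_n')$ and $F(\phi_n'\otimes\id_\CD)$. So the same limit computes $F(\id_{A'}\otimes\eins)$, and it is therefore bijective.
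\end{proof}

\begin{lemma} \label{projections}
If $A$ is homotopically $\CO_\infty$-stable, then every non-zero projection in $A\otimes\CK$ is properly infinite.
\end{lemma}
\begin{proof}
The map $V(A)\to V(A\otimes\CO_\infty)$ is an isomorphism of monoids. For every projection $p$, one has $2[p\otimes\eins]\leq[p\otimes\eins]$ in the algebraic order of the target. Hence $2[p]\leq[p]$.
\end{proof}

To obtain unital examples, we will have to pass to corners.

\begin{lemma} \label{corners}
Let $A$ and $A'$ be linked through systems with injective connecting maps, and let $q'\in A'$ be a non-zero projection. Then there is a non-zero projection $q\in A$ such that $qAq$ and $q'A'q'$ are linked through systems with unital connecting maps.
\end{lemma}
\begin{proof}
After replacing $q'$ by an equivalent projection and discarding finitely many terms, we may assume that $q'$ comes from a projection $q_0=q_0'\in A_0$. Put $q_{n+1}=\phi_n(q_n)$ and $q_{n+1}'=\phi_n'(q_n')$. Let $q$ be the image of $q_0$ in $A$.

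We inductively choose unitaries $u_n$ in the unitization of $A_n$, homotopic to $\eins$, with $u_nq_n'u_n^*=q_n$. Start with $u_0=\eins$. Given $u_n$, there is a homotopy $(\psi_s)_{s\in[0,1]}$ from $\phi_n$ to $\phi_n'\circ\ad(u_n^*)$. The path of projections $\psi_s(q_n)$ runs from $q_{n+1}$ to $q_{n+1}'$. Choose a continuous path of unitaries $w_s$ with $w_0=\eins$ and $w_s\psi_s(q_n)w_s^*=q_{n+1}$, and put $u_{n+1}=w_1$.

The maps $\ad(w_s)\circ\psi_s$ restrict to a homotopy of unital $*$-homomorphisms $q_nA_nq_n\to q_{n+1}A_{n+1}q_{n+1}$ from $\phi_n$ to $\ad(u_{n+1})\circ\phi_n'\circ\ad(u_n^*)$. The limit along the former maps is $qAq$. The limit along the latter maps is isomorphic to $q'A'q'$.
\end{proof}


\section{A quasi-free flow}

\noindent
We now construct the building block for our examples. The maps $\rho_j$ and the line bundles below, as well as the Euler class computation in \ref{euler}, follow Rørdam \cite{Rordam03}. We add a flow, whose dual provides the homotopies, together with a space $Y$ and an involution that serve to prescribe the $K$-theory.

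\begin{nota} \label{spaces}
Fix a space $Y_0$. Let $Y=Y_0\times\IR$, and let $y\mapsto\bar y$ be the reflection in the second coordinate.

Let $J=\IZ\setminus\set{0}$, and let $I$ be the set of finite words in the alphabet $J$. The empty word is included and is denoted by $0$. Concatenation is written as juxtaposition, and $Sj=\set{wj\mid w\in S}$ for $S\subset I$. The word $\bar w$ is obtained from $w$ by changing the sign of every letter.

Let $Z=(S^2)^I$, with the involution given by $\bar z_w=z_{\bar w}$. Fix a point $z^*\in Z$ all of whose coordinates are equal. Put $T=Y\times(0,1)$ and
\[
X=\big(Y\times[0,1)\times Z\big)\setminus\big(Y\times\set{0}\times\set{z^*}\big).
\]
This is a locally compact space that contains $T\times Z$ as a dense open subset. Both $T$ and $X$ inherit involutions, which act trivially on the interval.

Let $H\subset S^2\times\IC^2$ be the Hopf line bundle. For a finite set $S\subset I$, let $H_S$ be the line bundle over $Z$ whose fibre at $z$ is $\bigotimes_{v\in S}H_{z_v}$. For $S=\varnothing$, this is the trivial line bundle.
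\end{nota}

\begin{defi} \label{family}
Choose countable dense subsets $T_0\subset T$ and $Z_0\subset Z$. Choose a sequence $(\tau_j,c_j,F_j,a_j)_{j\geq 1}$ that takes every value in the countable set
\[
T_0\times Z_0\times\set{\text{finite subsets of }I}\times\IQ
\]
infinitely often. Extend it to $J$ by $(\tau_{-j},c_{-j},F_{-j},a_{-j})=(\bar\tau_j,\bar c_j,\bar F_j,a_j)$. For $j\in J$, define $\rho_j:Z\to Z$ and $\varphi_j:X\to T\times Z\subset X$ by
\[
\rho_j(z)_w=\begin{cases}(c_j)_w &,\quad w\in F_j\\ z_{wj} &,\quad w\notin F_j\end{cases}
\qquad\text{and}\qquad \varphi_j(y,r,z)=(\tau_j,\rho_j(z)).
\]
Let $L_j=H_{F_jj}$. We use the same symbol for its pullbacks to $X$ and to $X\times\IR$. Let $E=\bigoplus_jE_j$ be the correspondence associated with $(\varphi_j,L_j)_{j\in J}$, and put $R=\CT_E$.
\end{defi}

\begin{defi} \label{actions}
The universal property of $R$ yields a flow $\alpha$ with
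\[
\alpha_t(k)=k,\qquad \alpha_t(\xi)=e^{ita_j}\xi\qquad\text{for}~k\in\CC_0(X),~\xi\in E_j.
\]
We have $\varphi_{-j}(\bar x)=\overline{\varphi_j(x)}$, and the fibre of $L_{-j}$ at $\bar x$ is the fibre of $L_j$ at $x$. So the formulas $\nu(k)(x)=k(\bar x)$ and $\nu(\xi)(x)=\xi(\bar x)$ define an automorphism $\nu$ of $R$ that maps $E_j$ onto $E_{-j}$. It commutes with $\alpha$ because $a_{-j}=a_j$.

Put $D=R\rtimes_\alpha\IR$, with dual flow $\theta$. The automorphism of $D$ induced by $\nu$ is again denoted $\nu$. It commutes with $\theta$.
\end{defi}

\begin{prop} \label{RD}
Both $R$ and $D$ are separable, simple, nuclear, eventually infinite and satisfy the UCT. Moreover $K_i(R)\cong K_i(\CC_0(Y_0))$ for $i=0,1$, and $\nu$ acts on these groups as multiplication by $-1$.
\end{prop}
\begin{proof}
Define $\tilde\varphi_j:X\times\IR\to X\times\IR$ by $\tilde\varphi_j(x,s)=(\varphi_j(x),s+a_j)$. We claim that $(\tilde\varphi_j,L_j)_{j\in J}$ is ample. Let $(x,s)$ be given. Every non-empty open subset of $X\times\IR$ contains a set of the form
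\[
\set{\tau}\times\set{z\in Z\mid z_w=c_w~\text{for all}~w\in F}\times\set{s+a}
\]
with $\tau\in T_0$, $c\in Z_0$, $F\subset I$ finite and $a\in\IQ$. This set contains $\tilde\varphi_j(x,s)$ for each of the infinitely many $j$ with $(\tau_j,c_j,F_j,a_j)=(\tau,c,F,a)$. This gives \ref{ample}\ref{ample:a}. For \ref{ample}\ref{ample:b}, take a non-empty open set $T_1$ that is relatively compact in $T$, and put $U_0=T_1\times Z\times(-1,1)$. Then use the indices $j$ with $F_j=\varnothing$, $\tau_j\in T_1$ and $|s+a_j|<1$. Omitting the last coordinate, we see that $(\varphi_j,L_j)_{j\in J}$ is ample as well. So \ref{simple} applies to $R$.

Let $\tilde E$ be the correspondence associated with $(\tilde\varphi_j,L_j)_{j\in J}$. It is the closed span of the elements $\xi\otimes g$ with $\xi\in E_j$ and $g\in\CC_0(\IR)$. In $\CM(D)$, the element $\lambda(g)$ commutes with $\CC_0(X)$, and the relation $\lambda_t\xi=e^{ita_j}\xi\lambda_t$ gives
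\begin{equation} \label{commutation}
\lambda(g)\xi=\xi\lambda\big(g(\,\cdot+a_j)\big),\qquad \xi\in E_j.
\end{equation}
Hence the assignments $k\otimes g\mapsto k\lambda(g)$ and $\xi\otimes g\mapsto\xi\lambda(g)$ respect the inner product and the left action of $\tilde E$. They induce a $*$-homomorphism $\CT_{\tilde E}\to D$. If $\xi_i\in E_{j_i}$ and $g\in\CC_c(\IR)$, and if $g'\in\CC_c(\IR)$ equals $1$ on a sufficiently long interval, then \eqref{commutation} gives
\[
\xi_1\cdots\xi_m\lambda(g)=\xi_1\lambda(g')\cdots\xi_{m-1}\lambda(g')\,\xi_m\lambda(g).
\]
So the image contains these elements and their adjoints. By \eqref{commutation} again, it contains all products $\xi_1\cdots\xi_m\eta_n^*\cdots\eta_1^*\lambda(g)$, and thus it is all of $D$. Since $\CT_{\tilde E}$ is simple, we get $D\cong\CT_{\tilde E}$. So \ref{simple} applies to $D$, too.

Finally, consider the exact sequence
\[
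0\to\CC_0(X)\to\CC_0(Y\times[0,1)\times Z)\to\CC_0(Y)\to 0,
\]
which respects the involutions. Its middle term is contractible. So there are isomorphisms $K_i(R)\cong K_i(\CC_0(X))\cong K_{i+1}(\CC_0(Y_0\times\IR))$ that intertwine the involutions. The last group is isomorphic to $K_i(\CC_0(Y_0))$, and the reflection of $\IR$ acts on it as $-1$.
\end{proof}

\begin{nota} \label{fock}
We extend the data of \ref{family} from letters to words. For the empty word, let $\varphi_0$ and $\rho_0$ be the identity maps, $L_0$ the trivial line bundle and $a_0=0$. Then put
\[
\varphi_{wj}=\varphi_w\circ\varphi_j,\quad \rho_{wj}=\rho_w\circ\rho_j,\quad L_{wj}=\rho_j^*L_w\otimes L_j,\quad a_{wj}=a_w+a_j.
\]
Let $E_w$ be the module $\Gamma_0(L_w)$ over $\CC_0(X)$, with left action through $\varphi_w$. The map $\xi\otimes\eta\mapsto(\xi\circ\varphi_j)\otimes\eta$ identifies $E_w\otimes E_j$ with $E_{wj}$. So the Fock module of $E$ is $\bigoplus_{w\in I}E_w$.

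Fix $\tau\in T$. Restricting sections to $\set{\tau}\times Z\cong Z$, we obtain a non-degenerate representation $\Pi$ of $R$ on the Hilbert $\CC(Z)$-module
\[
\CH=\bigoplus_{w\in I}\CH_w,\qquad \CH_w=\set{\text{continuous sections of }L_w\text{ over }Z}.
\]
Here $\Pi(E_j)\CH_w\subset\CH_{jw}$. As $a_{jw}=a_j+a_w$, the unitaries acting as $e^{ita_w}$ on $\CH_w$ implement $\alpha$. We thus get a representation of $D$ on $\CH$, again denoted $\Pi$. For $k\in\CC_0(X)$ and $g\in\CC_0(\IR)$, the operator $\Pi(k\lambda(g))$ acts on $\CH_w$ as multiplication by the function
\begin{equation} \label{diagonal}
z\mapsto g(a_w)\,k(\varphi_w(\tau,z)).
\end{equation}
We write $\Omega$ for the constant function $1$ in $\CH_0=\CC(Z)$.
\end{nota}

\begin{lemma}[cf.\ \cite{Rordam03}] \label{euler}
For $w\in I$, put $\Lambda_w=\rho_w^*H_{\set{0}}\otimes L_w$. Let $W\subset I$ be finite. Then every continuous section of $\bigoplus_{w\in W}\Lambda_w$ vanishes at some point of $Z$.
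\end{lemma}
\begin{proof}
For every finite $S\subset I$, we have $\rho_j^*H_S\cong H_{(S\setminus F_j)j}$, and hence
\[
\rho_j^*H_S\otimes L_j\cong H_{(S\cup F_j)j}.
\]
Since $\Lambda_{wj}=\rho_j^*\Lambda_w\otimes L_j$, induction gives $\Lambda_w\cong H_{S_w}$, where $S_0=\set{0}$ and $S_{wj}=(S_w\cup F_j)j$. The same induction shows $w\in S_w$.

We may assume $W\neq\varnothing$. Let $S=\bigcup_{w\in W}S_w$, and embed $(S^2)^S$ into $Z$ by fixing the other coordinates. The integral cohomology ring of $(S^2)^S$ is $\IZ[x_v\mid v\in S]/(x_v^2\mid v\in S)$, where $x_v$ is the first Chern class of $H_{\set{v}}$. The Euler class of the restriction of $\bigoplus_{w\in W}\Lambda_w$ is
\[
\prod_{w\in W}~\sum_{v\in S_w}x_v.
\]
Upon expanding this product, all terms have non-negative coefficients, and the square-free monomial $\prod_{w\in W}x_w$ occurs at least once. So the Euler class is non-zero, which rules out a nowhere vanishing section.
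\end{proof}

We arrive at the statement for which $D$ was designed. It says that arbitrarily many dual translates of one positive element fail to dominate another, although a fixed number of copies of it dominate everything.

\begin{prop} \label{obstruction}
There are non-zero, positive, $\nu$-invariant elements $e\in D$ and $f\in M_2(D)$ such that
\[
\big\|e-x^*\big(f\oplus\theta_1(f)\oplus\dots\oplus\theta_{N-1}(f)\big)x\big\|\geq 1
\]
for every $N\geq 1$ and every column $x\in M_{2N\times 1}(D)$.
\end{prop}
\begin{proof}
Choose a positive function $k\in\CC_c(T)$ that is invariant under the involution and satisfies $k(\tau)=1$. Choose a positive function $g\in\CC_c(\IR)$ supported in $(-\frac12,\frac12)$ with $g(0)=1$. Let $p\in M_2(\CC(Z))$ be the projection onto $H_{\set{0}}\subset Z\times\IC^2$. It is invariant under the involution because $\bar 0=0$. Regarding $\CC_0(T\times Z)$ as an ideal in $\CC_0(X)$, put
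\[
e=(k\otimes\eins)\lambda(g),\qquad f=(k\otimes p)\lambda(g).
\]
These elements are positive and $\nu$-invariant. By \eqref{diagonal}, they are non-zero and $\Pi(e)\Omega=\Omega$.

Write $f_N=\bigoplus_{m=0}^{N-1}\theta_m(f)$, and suppose that $\|e-x^*f_Nx\|<1$ for some column $x$. Consider the vector
\[
\zeta=\Pi(f_N)^{1/2}\Pi(x)\Omega~\in~\bigoplus_{m=0}^{N-1}~\bigoplus_{w\in I}~\IC^2\otimes\CH_w,
\]
with components $\zeta_{m,w}$. We have $\|1-\langle\zeta,\zeta\rangle\|<1$, so the function $\langle\zeta,\zeta\rangle$ is strictly positive on $Z$. The series $\sum_{m,w}\langle\zeta_{m,w},\zeta_{m,w}\rangle$ converges uniformly to it. Hence there is a finite set $W\subset I$ such that the sections $\zeta_{m,w}$, for $0\leq m<N$ and $w\in W$, have no common zero.

By \eqref{diagonal}, the operator $\Pi(\theta_m(f))$ acts on $\IC^2\otimes\CH_w$ as a non-negative multiple of $g(a_w+m)\cdot(p\circ\rho_w)$. Therefore $\zeta_{m,w}$ is a section of $\Lambda_w$, and it is zero unless $|a_w+m|<\frac12$. For each $w$, this inequality holds for at most one integer $m$. It follows that $\big(\sum_m\zeta_{m,w}\big)_{w\in W}$ is a nowhere vanishing section of $\bigoplus_{w\in W}\Lambda_w$, contrary to \ref{euler}.
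\end{proof}


\section{Crossed products}

\noindent
In this section, the flow $\alpha$ is combined with a product type flow whose frequencies are the powers of $5$. We use $5\times 5$ matrices because $5=3+2$ and $3-2=1$: three copies of the identity and two copies of $\nu$ create multiplicity without changing the $K$-theory. A simpler variant with less control over the $K$-theory is given in \ref{CAR}.

\begin{nota}
For a \cstar-algebra $C$, put $C_n=C\otimes M_5^{\otimes n}$, so that $C_{n+1}=C_n\otimes M_5$. Let $e_{00},\dots,e_{44}$ be the diagonal matrix units of $M_5$. Given automorphisms $\sigma_0,\dots,\sigma_4$ of $C$, consider the injective $*$-homomorphism
\[
\diag(\sigma_0,\dots,\sigma_4):C_n\to C_{n+1},\qquad x\mapsto\sum_{l=0}^4(\sigma_l\otimes\id)(x)\otimes e_{ll}.
\]
\end{nota}

\begin{lemma} \label{kirchberg}
Let $C$ be separable, simple, nuclear and eventually infinite, and let $\sigma$ be an automorphism of $C$. Then the limit of the $C_n$ along the maps $\diag(\id,\id,\id,\sigma,\sigma)$ is a Kirchberg algebra.
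\end{lemma}
\begin{proof}
The limit is separable, simple, nuclear and infinite-dimensional. Let $b$ be a non-zero positive element in it. Approximating $b$ and cutting down by functional calculus, we find $n$ and a non-zero positive $b_0\in C_n$ with $b_0\precsim b$. Choose $N$ for $b_0$ as in \ref{evinf}. The image of $b_0$ in $C_{n+m}$ is a block diagonal matrix in which $b_0$ occurs at least $3^m$ times. Once $3^m\geq N$, every positive $c\in C_{n+m}$ thus satisfies $c\precsim b$. Such elements are dense in the positive cone of the limit, and the claim follows from \ref{pi}.
\end{proof}

\begin{defi} \label{beta}
Let $R$, $\alpha$ and $\nu$ be as in the previous section. Put
\[
B=\varinjlim\,(R_n,\iota_n),\qquad \iota_n=\diag(\id,\id,\id,\nu,\nu).
\]
Define diagonal matrices $h_n\in M_5^{\otimes n}$ by $h_0=0$ and
\[
h_{n+1}=h_n\otimes\eins+\eins\otimes\sum_{l=0}^4 l\,5^n e_{ll}.
\]
Equip $R_n$ with the flow $\alpha_t\otimes\ad(e^{ith_n})$. Since $\nu$ commutes with $\alpha$, the maps $\iota_n$ are equivariant. Let $\beta$ be the limit flow on $B$.
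\end{defi}

\begin{prop} \label{core}
With the above notation, the following hold:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $B$ is a UCT Kirchberg algebra with $K_i(B)\cong K_i(\CC_0(Y_0))$ for $i=0,1$. \label{core:1}
\item $B\rtimes_\beta\IR$ is separable, simple, nuclear and satisfies the UCT. It is linked to a UCT Kirchberg algebra through systems with injective connecting maps. \label{core:2}
\item $B\rtimes_\beta\IR$ is not purely infinite. \label{core:3}
\item For $t\neq 0$, the automorphism $\beta_t$ is not implemented by a unitary in $\CM(B)$. \label{core:4}
\end{enumerate}
\end{prop}
\begin{proof}
\ref{core:1}: By \ref{RD} and \ref{kirchberg}, $B$ is a Kirchberg algebra. It satisfies the UCT as a limit of nuclear \cstar-algebras that do. Each $\iota_n$ induces the map $3\id+2\nu_*=\id$ on $K_i(R)$, so $K_i(B)\cong K_i(R)$.

\ref{core:2}: The crossed product $B\rtimes_\beta\IR$ is the limit of the crossed products $R_n\rtimes\IR$. The flow on $R_n$ is exterior equivalent to $\alpha\otimes\id$, which gives isomorphisms $\Psi_n:R_n\rtimes\IR\to D_n$ with
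\[
\Psi_n\Big(\int x(t)\lambda_t\,dt\Big)=\int x(t)\,(\lambda_t\otimes e^{ith_n})\,dt,\qquad x\in\CC_c(\IR,R_n).
\]
By the definition of $h_{n+1}$, we have
\[
\lambda_t\otimes e^{ith_{n+1}}=\sum_{l=0}^4\theta_{l5^n}(\lambda_t)\otimes e^{ith_n}\otimes e_{ll}.
\]
Hence $\Psi_{n+1}\circ(\iota_n\rtimes\IR)\circ\Psi_n^{-1}=\phi_n^{(1)}$, where for $0\leq s\leq 1$ we set
\[
\phi_n^{(s)}=\diag\big(\id,~\theta_{s5^n},~\theta_{2s5^n},~\nu\theta_{3s5^n},~\nu\theta_{4s5^n}\big):D_n\to D_{n+1}.
\]
We conclude that
\begin{equation} \label{limit}
B\rtimes_\beta\IR\cong\varinjlim\,(D_n,\phi_n^{(1)}).
\end{equation}
By \ref{RD}, this limit is separable, simple, nuclear and satisfies the UCT. As $\theta$ is point-norm continuous, $\phi_n^{(1)}$ is homotopic to $\phi_n^{(0)}=\diag(\id,\id,\id,\nu,\nu)$. The limit along the maps $\phi_n^{(0)}$ is a UCT Kirchberg algebra by \ref{RD} and \ref{kirchberg}.

\ref{core:3}: Let $e$ and $f$ be as in \ref{obstruction}. They are $\nu$-invariant, and every integer $0\leq m<5^n$ has a unique expansion in base $5$. So up to the order of the summands, their images at the $n$-th stage of \eqref{limit} are
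\[
e^{(n)}=\bigoplus_{m=0}^{5^n-1}\theta_m(e)\qquad\text{and}\qquad f^{(n)}=\bigoplus_{m=0}^{5^n-1}\theta_m(f).
\]
If the limit were purely infinite, then we would have $e\precsim f$ there. The connecting maps are isometric, so there would be $n$ and $y\in M_{2\times 1}(D_n)$ with $\|e^{(n)}-y^*f^{(n)}y\|<1$. View $y$ as a matrix over $D$, and let $x$ be its column belonging to the summand $m=0$ of $e^{(n)}$. Then $\|e-x^*f^{(n)}x\|<1$, which is impossible by \ref{obstruction}.

\ref{core:4}: We first find a $\beta$-invariant pure state. Evaluating the representation of \ref{fock} at a point of $Z$ gives a Hilbert space representation of $R$ with cyclic vector $\Omega$. The ranges of the operators coming from $E$ span a dense subspace of $\Omega^\perp$. So the projection onto $\IC\Omega$ lies in the weak closure of the image, and the representation is irreducible. The vector state $\omega_0$ of $\Omega$ is therefore pure, and it is $\alpha$-invariant. Tensoring it with $n$ copies of the pure state of $M_5$ supported on $e_{00}$ gives invariant pure states on the algebras $R_n$, which are compatible with the maps $\iota_n$. They define an invariant pure state $\omega$ on $B$.

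Suppose that $\beta_t=\ad(u)$ for a unitary $u\in\CM(B)$. Each $\beta_s(u)$ also implements $\beta_t$, so it is a scalar multiple of $u$ by the simplicity of $B$. Since $\omega$ is pure and $\ad(u)$-invariant, its extension to $\CM(B)$ satisfies $|\omega(u)|=1$. The equation $\omega(\beta_s(u))=\omega(u)$ then forces $\beta_s(u)=u$. Hence $u^*\lambda_t$ is a central multiplier of $B\rtimes_\beta\IR$, and so it is a scalar by \ref{core:2}. The dual flow multiplies it by $e^{ist}$, and thus $t=0$.
\end{proof}

We can now prove the main theorem of the paper. Recall that every pair of countable abelian groups occurs as the $K$-theory of $\CC_0(Y_0)$ for some space $Y_0$; see \cite[Section 23.10]{BlaKK}.

\begin{theorem} \label{main}
Let $C$ be a Kirchberg algebra satisfying the UCT. Then there is a separable, simple, nuclear \cstar-algebra $A$ satisfying the UCT, which is unital if $C$ is unital and stable otherwise, such that:
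\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $A$ is linked to $C$, and in particular shape equivalent to $C$. \label{main:1}
\item $A$ is homotopically $\CO_\infty$-stable, and $A\otimes\CO_\infty\cong C$. \label{main:2}
\item Every non-zero projection in $A\otimes\CK$ is properly infinite, and $V(A)\cong V(C)$. \label{main:3}
\item $A$ is not purely infinite. It has a non-zero hereditary subalgebra that contains no non-zero projection. \label{main:4}
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $Y_0$ with $K_{i+1}(\CC_0(Y_0))\cong K_i(C)$ for $i=0,1$, and put $A^s=(B\rtimes_\beta\IR)\otimes\CK$. By Connes' Thom isomorphism \cite{Connes} and \ref{core}\ref{core:1}, we have $K_i(A^s)\cong K_{i+1}(B)\cong K_i(C)$. By \ref{core}\ref{core:2}, $A^s$ is linked to a stable UCT Kirchberg algebra. The latter has the same $K$-groups as $A^s$, so it is isomorphic to $C\otimes\CK$ by \ref{KP}.

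If $C$ is stable, put $A=A^s$. If $C$ is unital, apply \ref{corners} to a projection in $C\otimes\CK$ whose corner is isomorphic to $C$, and let $A=qA^sq$ be the resulting corner. In either case, $A$ is stably isomorphic to $B\rtimes_\beta\IR$. So it is separable, simple, nuclear and satisfies the UCT, and \ref{main:1} holds.

As $C\cong C\otimes\CO_\infty$, the first part of \ref{main:2} follows from \ref{linked}. The UCT Kirchberg algebra $A\otimes\CO_\infty$ has the same $K$-groups as $A$, and hence as $C$. In the unital case, these identifications preserve the class of the unit because the connecting maps in \ref{corners} are unital. So $A\otimes\CO_\infty\cong C$ by \ref{KP}. Statement \ref{main:3} follows from \ref{main:2} and \ref{projections}.

By \ref{core}\ref{core:3} and \ref{pi}, $A$ is not purely infinite. Thus some non-zero hereditary subalgebra of $A$ contains no infinite projection. By \ref{main:3}, it contains no non-zero projection at all.
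\end{proof}

Taking $C=\CO_2$, we obtain the answer to the question from the introduction:

\begin{cor}
There is a unital, separable, simple, nuclear \cstar-algebra $A$ that is not purely infinite, and such that every non-zero projection in $A\otimes\CK$ is properly infinite and Murray--von Neumann equivalent to $\eins_A$.
\end{cor}

\begin{theorem} \label{flows}
Every Kirchberg algebra $C$ satisfying the UCT admits a pointwise outer flow $\gamma$ such that $C\rtimes_\gamma\IR$ is simple and not purely infinite, while $(C\rtimes_\gamma\IR)\otimes\CK$ is linked to a Kirchberg algebra. In particular, $C\rtimes_\gamma\IR$ has no non-zero, densely defined, lower semicontinuous trace.
\end{theorem}
\begin{proof}
Choose $Y_0$ with $K_i(\CC_0(Y_0))\cong K_i(C)$. Then $B\otimes\CK\cong C\otimes\CK$ by \ref{core}\ref{core:1} and \ref{KP}. If $C$ is stable, then \ref{core} shows that $\gamma=\beta\otimes\id_\CK$ has the properties in the first sentence.

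If $C$ is unital, choose a projection $q\in B\otimes\CK$ whose corner is isomorphic to $C$. The domain of the generator $\delta$ of $\beta\otimes\id_\CK$ is a dense $*$-subalgebra closed under holomorphic functional calculus, so we may assume that it contains $q$. The self-adjoint element $h=i(\delta(q)q-q\delta(q))$ satisfies $\delta(q)+[ih,q]=0$. Hence $\delta+[ih,\,\cdot\,]$ generates a flow that is exterior equivalent to $\beta\otimes\id_\CK$ and fixes $q$. Let $\gamma$ be its restriction to the corner. Then $C\rtimes_\gamma\IR$ is isomorphic to a full corner of $(B\rtimes_\beta\IR)\otimes\CK$, and so the two algebras are stably isomorphic. An automorphism is inner precisely when its class in the Picard group is trivial \cite[Section 3]{BGR}, so outerness passes to invariant full corners. Thus \ref{core} gives the required properties in this case as well.

By \ref{linked} and \ref{projections}, the simple \cstar-algebra $(C\rtimes_\gamma\IR)\otimes\CK$ contains a non-zero properly infinite projection. A densely defined, lower semicontinuous trace is finite on this projection and must therefore vanish on it. By simplicity, the trace is zero.
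\end{proof}


\section{Concluding remarks}

\begin{rem}
Let $A$ be one of the unital algebras from \ref{main}. In view of \ref{functors}, the inclusion $\CU(A)\to\CU(A\otimes\CO_\infty)$ is a weak homotopy equivalence, so $A$ is $K_1$-injective. Nevertheless, $A$ is not $\CZ$-stable, because a simple, nuclear, $\CZ$-stable \cstar-algebra with an infinite projection is purely infinite \cite[4.1.10]{Rordam02}.

For the same reason, the flows in \ref{flows} are not equivariantly $\CZ$-stable. In the unital case, \cite{Kishimoto} shows that they do not have the Rokhlin property. So pointwise outerness together with a simple and traceless crossed product implies neither property for a flow on a Kirchberg algebra.
\end{rem}

The role of the frequencies is easiest to see for the CAR algebra.

\begin{example} \label{CAR}
Given integers $m_0,m_1,\dots$, consider the periodic flow
\[
\gamma_t=\bigotimes_{n\geq 0}\ad\begin{pmatrix}1&0\\0&e^{itm_n}\end{pmatrix}\quad\text{on}\quad M_{2^\infty}.
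\]
As in \ref{core}\ref{core:2}, the crossed product $(R\otimes M_{2^\infty})\rtimes_{\alpha\otimes\gamma}\IR$ is the limit of the algebras $D\otimes M_2^{\otimes n}$ along the maps $\diag(\id,\theta_{m_n})$. For every choice of $(m_n)_n$, it is thus linked to $D\otimes M_{2^\infty}$.

The choice $m_n=1$ gives the strongly self-absorbing circle action from \cite[5.4]{Szabo}. After $2m$ steps, the image of a positive element $b$ then contains $\binom{2m}{m}$ copies of $\theta_m(b)$. The number $N$ in \ref{evinf} is unchanged by automorphisms, so the proof of \ref{kirchberg} shows that the crossed product is purely infinite. For $m_n=2^n$, every translate occurs only once, and the proof of \ref{core}\ref{core:3} shows that the crossed product is not purely infinite.
\end{example}

Among unital, separable, simple, nuclear and $\CZ$-stable \cstar-algebras whose projections separate traces, homotopy equivalence implies isomorphism by a theorem of Schafhauser \cite{Schafhauser}. The homotopies in \ref{core} do not combine to a homotopy on the limit in any evident way, and \ref{main} only provides a shape equivalence. This suggests:

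\begin{question}
Is there a simple, nuclear \cstar-algebra that is homotopy equivalent to $\CO_2$, but not purely infinite?
\end{question}

The UCT enters our construction through the commutative coefficient algebra $\CC_0(X)$. The proof of \ref{obstruction} depends on the fact that every word contributes a bundle of rank one, so it does not carry over to arbitrary nuclear coefficients.

\begin{question}
Is every Kirchberg algebra, with or without the UCT, shape equivalent to a simple, nuclear \cstar-algebra that is not purely infinite?
\end{question}


\end{document}
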